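\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Kil}{\operatorname{Kil}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fk}{{\mathfrak k}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\bM}{{\mathbf M}}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title[Stable varifolds in coadjoint orbits]{Stable two-dimensional varifolds in coadjoint orbits of compact Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 49Q20; Secondary 53C42, 53C30, 32C30}
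\keywords{Stable varifold, stable current, coadjoint orbit, flag manifold, K\"ahler metric, reciprocity}

\begin{abstract}
Lawson and Simons showed that the stable integral cycles in complex projective space are algebraic. We solve the corresponding problem in dimension two, for integral varifolds, in all coadjoint orbits of compact Lie groups and for all of their invariant K\"ahler metrics. A stable varifold consists of finitely many pieces of algebraic curves, joined according to an explicit balancing condition, and it minimizes area in its isotopy class.

Its regularity is governed by the largest number of pairwise non-adjacent marked nodes in the Dynkin diagram of the orbit. When this number is one, stable varifolds are holomorphic curves. When it is two, they are branched minimal surfaces, not always holomorphic. When it is three or more, there are stable cycles with a whole circle of singular points.
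\end{abstract}

\maketitle

\section*{Introduction}

A holomorphic curve in a K\"ahler manifold minimizes area, and so it is stable. Lawson and Simons \cite{LS} proved a converse for complex projective space with the Fubini--Study metric: every stable closed integral current is an algebraic cycle. Their theorem assumes no regularity, and obtains it as part of the conclusion. Complex projective space is the simplest coadjoint orbit, and the coadjoint orbits of compact Lie groups are exactly the compact simply connected homogeneous K\"ahler manifolds \cite[chapter 8]{Bes}. This raises the problem of determining the stable cycles in the other orbits. The purpose of this paper is to solve that problem in real dimension two. We work with integral varifolds, so neither smoothness nor orientability is assumed. We do not treat cycles of higher dimension.

The stable currents in the other compact symmetric spaces of rank one were found by Ohnita \cite{Ohn}. In higher rank, the results for surfaces that I know of concern smooth objects. Following work of Siu and Yau \cite{SY} and of Siu \cite{Siu} on spheres, Ohnita and Udagawa \cite{OU}, and Burns, Burstall, de Bartolomeis and Rawnsley \cite{BBBR}, proved that a stable harmonic map from a closed Riemann surface to an irreducible compact Hermitian symmetric space is holomorphic or antiholomorphic. Smooth stable submanifolds of products with a sphere or a projective space as a factor are studied in \cite{TU,Ram}. For flag manifolds that are not symmetric, the stability of certain special harmonic maps is examined in \cite{PG}.

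Here is the answer. A coadjoint orbit $M$ is described by a set $I$ of marked nodes in a Dynkin diagram, and for each $i\in I$ it has a holomorphic projection $\pi_i$ onto an orbit $M_i$ with only one marked node. Call a closed surface in $M$ a \emph{signed curve} if each $\pi_i$ is holomorphic or antiholomorphic on it. Theorem~\ref{thm:main} says that an integral $2$-varifold is stable exactly when it consists of finitely many semialgebraic pieces of signed curves, and becomes a cycle when it is oriented by means of any one of the $\pi_i$. In particular, stability does not depend on which invariant K\"ahler metric is used for the given complex structure.

The pieces need not fit together into closed surfaces. Let $\iota(M)$ be the largest number of pairwise non-adjacent nodes in $I$. Corollary~\ref{cor:tri} says that the conclusion of Lawson and Simons holds in dimension two exactly when $\iota(M)=1$. This includes every orbit with second Betti number one, and so all Grassmannians and all irreducible quadrics of dimension at least three. All stable $2$-varifolds are branched minimal surfaces exactly when $\iota(M)\le2$. When $\iota(M)\ge3$, as for $S^2\times S^2\times S^2$ or the full flag manifold of $SU(6)$, there is a stable integral cycle made of four discs that meet along a circle. So the classification for cycles is not the one that smooth surfaces would lead one to expect.

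The averaging of the second variation over holomorphic gradient fields is due to Lawson and Simons. The further step of treating these fields as Jacobi fields, in order to get a condition on the curvature, is used for harmonic maps in \cite{BBBR}. For projective space the proof can then be finished with the structure theorems of King \cite{Kin} and of Harvey and Shiffman \cite{HS} for currents with complex tangent planes. Those theorems do not apply here, because the complex structure for which a tangent plane is complex may change measurably from point to point. We replace them by an unsigned form of Weil's reciprocity law.

In Section~\ref{sec:curv} we describe the K\"ahler structure and compute its curvature. In Section~\ref{sec:pairs} we solve, at the level of the Lie algebra, the equations that stability will impose on a tangent plane, and in Section~\ref{sec:var} we derive those equations and a system of conservation laws. In Section~\ref{sec:rec} we prove the reciprocity law and deduce that a stable varifold is semialgebraic. Section~\ref{sec:class} contains the classification and its consequences.

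\section{The K\"ahler structure and its curvature}
\label{sec:curv}

Let $G$ be a compact connected semisimple Lie group with Lie algebra $\fg$, and let $\Kil$ be the negative of the Killing form. We extend all brackets and tensors complex-multilinearly. Fix a maximal torus, with root system $\Delta$, root spaces $\fg_\alpha\subset\fg_\bC$, and simple roots $\alpha_i$. We write $\alpha=\sum n_i(\alpha)\alpha_i$. Two nodes $i\ne j$ are \emph{adjacent} if $(\alpha_i,\alpha_j)\neq0$.

Choose a non-empty set $I$ of nodes, called \emph{marked}, and numbers $x_i>0$ for $i\in I$. The \emph{degree} of a root $\alpha$ is the vector $(n_i(\alpha))_{i\in I}$, and its \emph{level} is
\[
x(\alpha)=\sum_{i\in I}x_in_i(\alpha).
\]
Let $Z\in\fg$ be the element of the Lie algebra of the torus such that $\ad_Z=\sqrt{-1}\,x(\alpha)$ on $\fg_\alpha$, and let $K$ be its centralizer. We identify $\fg$ with its dual by $\Kil$. Then $M=G/K$ is the coadjoint orbit of $Z$, and every non-zero orbit arises in this way. The tangent space at the base point $o$ is $\fm=\fk^\perp$. We have $\fm_\bC=\fm^+\oplus\fm^-$, where $\fm^+$ and $\fm^-$ are the sums of the root spaces of positive and of negative level. The complex structure $J$ is $\sqrt{-1}$ on $\fm^+$. The metric is
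\[
g(v,w)=\Kil(|\ad_Z|v,w),
\]
and the K\"ahler form is $\omega(v,w)=g(Jv,w)$. See \cite[chapter 8]{Bes} or \cite[section 1]{Rie}. The manifold $M$ is simply connected.

For $i\in I$, let $M_i$ be the orbit obtained by marking only $i$, with $x_i=1$. The natural map $\pi_i\colon M\to M_i$ is a holomorphic submersion. Its differential at $o$ kills exactly the root spaces with $n_i(\alpha)=0$. Let $g_i$ and $\omega_i$ denote the metric and the K\"ahler form of $M_i$, and also their pull-backs to $M$. Then
\begin{equation}
\label{eq:sum}
g=\sum_{i\in I}x_ig_i,\qquad \omega=\sum_{i\in I}x_i\omega_i .
\end{equation}
The maps $\pi_i$ together embed $M$ in $\prod M_i$. By the Borel--Weil theorem each $M_i$ embeds holomorphically in a projective space $P_i$, and we fix such embeddings.

The Levi--Civita connection is $\nabla=\nabla^c+\Lambda$, where $\nabla^c$ is the canonical connection and $\Lambda$ is an invariant tensor. We use the formula for $\Lambda$ in theorem 3.3 of \cite{Rie}. After complexification it reads as follows. If $u,v\in\fm^+$ have levels $a,b$, and if $y\in\fm^-$, then
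\begin{equation}
\label{eq:LC}
\Lambda_uv=\frac{b}{a+b}\,[u,v],\qquad \Lambda_yv=[y,v]_+ ,
\end{equation}
where the subscript $+$ denotes the component in $\fm^+$. The remaining cases follow by conjugation. The curvature is \cite[chapter X]{KN}
\[
R(v,w)=[\Lambda_v,\Lambda_w]-\Lambda_{[v,w]_\fm}-\ad_{[v,w]_\fk}.
\]
The next formula is equivalent to ones found in \cite{Ito} and in proposition 2.1 of \cite{LP}. We need it in this form, in which the positivity of the coefficients is visible.

\begin{lemma}
\label{lem:curv}
Let $u,v\in\fm^+$ have levels $a,b$, let $y\in\fm^-$ have level $-c$, and suppose that $d=a+b-c>0$. Then
\[
R(u,y)v=\kappa_b\,[[y,u],v]+\kappa_a\,[[y,v],u],
\]
where
\[
\kappa_t=\min(1,t/d)-\frac{t}{a+b}>0\qquad\text{for }t=a,b.
\]
\end{lemma}

\begin{proof}
From \eqref{eq:LC} and the Jacobi identity we obtain
\begin{align*}
\Lambda_u\Lambda_yv&=\frac{\max(b-c,0)}{d}\,[u,[y,v]]=-\bigl(1-\min(1,a/d)\bigr)[[y,v],u],\\
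-\Lambda_y\Lambda_uv&=-\frac{b}{a+b}\bigl([[y,u],v]-[[y,v],u]\bigr).
\end{align*}
The bracket $[u,y]$ has level $a-c$. The last two terms of the curvature therefore contribute $(b/d)[[y,u],v]$ if $a>c$, and $[[y,u],v]$ if $a\le c$. In both cases the coefficient is $\min(1,b/d)$. Adding the three contributions gives the formula. The coefficients are positive because $t<a+b$ and $d<a+b$.
\end{proof}

For $X\in\fg$ let $\hat X$ be the vector field on $M$ that generates the action of $\exp(tX)$. For $X\in\fm$ and $w\in\fm$ we have, at $o$,
\begin{equation}
\label{eq:dX}
\nabla_w\hat X=-[w,X]_\fm+\Lambda_wX=\Lambda_Xw,
\end{equation}
the second equality expressing the vanishing of the torsion.

\section{Pairs of vectors annihilated by the curvature}
\label{sec:pairs}

In this section we work at the point $o$. For $u\in\fm^+$ we set
\[
I(u)=\{i\in I: d\pi_i(u)\ne0\},
\]
and we write $u=\sum u_r$ for the decomposition of $u$ according to degree. We consider vectors $u,v\in\fm^+$ such that
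\begin{align}
R(u,y)v&=0\quad\text{for all }y\in\fm^-,\label{eq:C1}\\
g(\nabla_u\hat X,\bar v)&=0\quad\text{for all }X\in\fg.\label{eq:C2}
\end{align}
Both conditions are symmetric in $u$ and $v$, the first by the Bianchi identity and the second because $\nabla\hat X$ is real and skew-symmetric. We begin with root vectors $e_\alpha\in\fg_\alpha$. Recall that distinct positive roots $\alpha,\beta$ are \emph{strongly orthogonal} if neither $\alpha+\beta$ nor $\alpha-\beta$ is a root, and that they are then orthogonal.

\begin{lemma}
\label{lem:roots}
Let $G$ be simple, and let $e_\alpha,e_\beta\in\fm^+$ be non-zero root vectors that satisfy \eqref{eq:C1}. Then one of the following holds.
\begin{enumerate}
\item The roots $\alpha,\beta$ are strongly orthogonal, and there is no $i\in I$ with $n_i(\alpha)>0$ and $n_i(\beta)>0$.
\item $G$ has type $G_2$, both nodes are marked, and $\{\alpha,\beta\}=\{\alpha_1,\alpha_1+\alpha_2\}$, where $\alpha_1$ is the short simple root.
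\end{enumerate}
\end{lemma}

\begin{proof}
Let $a=x(\alpha)$ and $b=x(\beta)$. We may assume that $a\le b$. Choose $y\in\fg_{-\alpha}$ so that $[e_\alpha,y]$ is the coroot of $\alpha$. If $\alpha=\beta$, then Lemma~\ref{lem:curv} gives $R(e_\alpha,y)e_\alpha=-2e_\alpha$. So $\alpha\ne\beta$.

Let $\beta-p\alpha,\dots,\beta+q\alpha$ be the $\alpha$-string through $\beta$. Then
\[
[[y,e_\alpha],e_\beta]=(q-p)e_\beta,\qquad [[y,e_\beta],e_\alpha]=-p(q+1)e_\beta .
\]
In Lemma~\ref{lem:curv} we have $c=a$ and $d=b$, so that
\[
0=R(e_\alpha,y)e_\beta=\frac{a}{a+b}\Bigl(q-p-\frac ab\,p(q+1)\Bigr)e_\beta .
\]
Thus either $p=q=0$, or $q>p\ge1$. Since $p+q\le3$, the second possibility gives $p=1$, $q=2$ and $b=3a$. A string of length four occurs only in $G_2$, and then $\alpha$ and $\beta-\alpha$ form a base of the root system, with $\alpha$ short. They have the positive levels $a$ and $2a$. They are therefore the simple roots, and both are marked. This is case (2).

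Now let $p=q=0$, and suppose that $n_i(\alpha)$ and $n_i(\beta)$ are both positive for some $i\in I$. Let $\Delta_0$ be the set of roots with $n_i=0$. Its span is the orthogonal complement of the $i$th fundamental weight, and both $\alpha$ and $\beta$ have positive inner product with that weight. Since $(\alpha,\beta)=0$, the orthogonal projections of $\alpha$ and $\beta$ to the span of $\Delta_0$ have negative inner product. On the span of an irreducible component of $\Delta_0$, the sum of the forms $(\nu,\cdot)(\nu,\cdot)$ over the roots $\nu$ of that component is a positive multiple of the inner product. Hence there is a $\nu\in\Delta_0$ with
\[
(\nu,\alpha)>0>(\nu,\beta).
\]
Then $\gamma=\alpha-\nu$ and $\beta+\nu$ are roots. Both have $n_i>0$, and so both have positive level. Take $y=e_{-\gamma}$. Then $[[y,e_\alpha],e_\beta]$ is a non-zero vector in $\fg_{\beta+\nu}$. It equals $[[y,e_\beta],e_\alpha]$, because $[e_\alpha,e_\beta]=0$. Lemma~\ref{lem:curv} now gives $R(e_\alpha,y)e_\beta\ne0$, a contradiction.
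\end{proof}

\begin{proposition}
\label{prop:pairs}
Let $u,v\in\fm^+$ satisfy \eqref{eq:C1} and \eqref{eq:C2}. Then:
\begin{enumerate}
\item the sets $I(u)$ and $I(v)$ are disjoint;
\item no node of $I(u)$ is adjacent to a node of $I(v)$;
\item $[u_r,v_s]=0$ for all degrees $r$ and $s$.
\end{enumerate}
\end{proposition}

\begin{proof}
The hypotheses and the conclusions decompose according to the simple ideals of $\fg$. So we may assume that $G$ is simple and that $u,v\ne0$.

Let $\ell$ be a linear functional that takes distinct values on distinct roots. Among the roots that occur in $u$, let $\alpha$ be the one with the largest value of $\ell$, and define $\beta$ in the same way for $v$. We call these the top roots for $\ell$. For $y\in\fg_{-\gamma}$, the component of $R(u,y)v$ of weight $\alpha+\beta-\gamma$ comes only from the components of $u$ and $v$ in $\fg_\alpha$ and $\fg_\beta$. Thus Lemma~\ref{lem:roots} applies to the top roots.

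We first exclude case (2) of that lemma. If it occurs, then $G$ has type $G_2$ and both nodes are marked. Case (1) is then impossible for every $\ell$, since it would force $\alpha$ and $\beta$ to be the two simple roots, which are not orthogonal. So the sum of the top roots is $2\alpha_1+\alpha_2$, both for $\ell$ and for $-\ell$. This implies that $u$ and $v$ are root vectors, say $u\in\fg_{\alpha_1}$ and $v\in\fg_{\alpha_1+\alpha_2}$. Condition \eqref{eq:C2} extends linearly to $X\in\fg_\bC$. For $X=e_{\alpha_2}$, equations \eqref{eq:dX} and \eqref{eq:LC} show that $\nabla_u\hat X$ is a non-zero multiple of $v$, which contradicts \eqref{eq:C2}. Hence case (1) holds for every $\ell$.

If $i\in I(u)\cap I(v)$, choose $\ell$ close to $n_i$. Both top roots then have $n_i>0$, which is impossible. This proves (1).

Suppose that $i\in I(u)$ and $j\in I(v)$ are adjacent, and choose $\ell$ close to $n_i+n_j$. By (1) we have $n_i(\alpha)>0=n_j(\alpha)$ and $n_j(\beta)>0=n_i(\beta)$. The Dynkin diagram is a tree and the support of a root is connected. So the supports of $\alpha$ and $\beta$ lie on opposite sides of the edge from $i$ to $j$, and
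\[
(\alpha,\beta)=n_i(\alpha)n_j(\beta)(\alpha_i,\alpha_j)<0 .
\]
This contradicts orthogonality and proves (2).

By (1), if $u_r$ and $v_s$ are non-zero then $r+s$ determines $r$ and $s$. Separating \eqref{eq:C1} according to degree, we see that it holds for each pair $u_r,v_s$. Take $y=\bar u_r$. Then $[y,v_s]=0$, because $s-r$ has entries of both signs. Lemma~\ref{lem:curv} gives $[[y,u_r],v_s]=0$, and hence $[y,[u_r,v_s]]=0$. Consequently
\[
\Kil\bigl([u_r,v_s],\overline{[u_r,v_s]}\bigr)=-\Kil\bigl([\bar u_r,[u_r,v_s]],\bar v_s\bigr)=0,
\]
which proves (3).
\end{proof}

\section{The second variation for coadjoint orbits}
\label{sec:var}

We recall the setting from \cite{Sim}. An \emph{integral $2$-varifold} $V$ in $M$ is given by a countably $2$-rectifiable set $A$ and a positive integer-valued function $\theta$ on $A$ that is integrable for the two-dimensional Hausdorff measure. Let $\mu$ be that measure on $A$ multiplied by $\theta$. At $\mu$-almost every point $p$ there is a tangent plane $S=S_p$. We will always let $e_1,e_2$ denote a $g$-orthonormal basis for $S$. For a diffeomorphism $\Psi$ of $M$, the mass of the image of $V$ is
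\[
\bM(\Psi_\#V)=\int\sqrt{\det\bigl((\Psi^*g)(e_j,e_k)\bigr)}\,d\mu .
\]

The varifold is \emph{stationary} if the mass has derivative zero at $t=0$ along the flow of every smooth vector field $W$, that is, if
\[
\int\sum_j g(\nabla_{e_j}W,e_j)\,d\mu=0.
\]
It is \emph{stable} if, in addition, the second derivative is always non-negative. For a stationary varifold the second derivative along a smooth path of diffeomorphisms depends only on the initial velocity, since the acceleration contributes a first variation. A closed integral current is stable in the sense of \cite{LS} exactly when its underlying varifold is stable.

For any symmetric $2$-tensor $h$ on $M$ we set
\[
\delta_h(W)=\frac12\int\sum_j(\cL_Wh)(e_j,e_j)\,d\mu ,
\]
where $\cL$ is the Lie derivative. We will use the following lemma twice.

\begin{lemma}
\label{lem:compare}
Let $V$ be stationary for $g$, and let $h$ be another Riemannian metric, with Levi--Civita connection $\nabla^h$. Then
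\[
\delta_h(W)=-\int h\Bigl(W,\ \sum_j(\nabla^h-\nabla)(e_j,e_j)\Bigr)\,d\mu .
\]
\end{lemma}

\begin{proof}
Write $h=g(L\,\cdot,\cdot)$. For any vector field $e$, differentiate the function $h(W,e)=g(LW,e)$ along $e$ using each of the two connections. This gives the pointwise identity
\[
\tfrac12(\cL_Wh)(e,e)=h(\nabla^h_eW,e)=g(\nabla_e(LW),e)-h\bigl(W,(\nabla^h-\nabla)(e,e)\bigr).
\]
Now sum over $e_1,e_2$, integrate, and apply stationarity to $LW$.
\end{proof}

To a plane $S$ with basis $e_1,e_2$ we attach vectors $u,v$ of type $(1,0)$ by
\[
\xi=e_1-\sqrt{-1}\,e_2=u+\bar v .
\]
Rotating the basis multiplies $u$ and $v$ by scalars of modulus one, and reversing its orientation interchanges them. By means of $G$ we can regard $u$ and $v$ as elements of $\fm^+$.

\begin{proposition}
\label{prop:stable}
If $V$ is stable, then the vectors $u,v$ attached to $S_p$ satisfy \eqref{eq:C1} and \eqref{eq:C2} for $\mu$-almost every $p$.
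\end{proposition}

\begin{proof}
For $X\in\fg$ let $Y=J\hat X$. This is a real holomorphic vector field. Let $\Phi_t$ be its flow, and set
\[
g^t=\Phi_t^*g,\qquad k=\cL_Yg=2g(J\nabla_\cdot\hat X,\cdot).
\]
There is a function $f$ with $df=\omega(\hat X,\cdot)$. Then $\omega(Y,\cdot)=-df\circ J$ and $Yf=|\hat X|^2$. Since $\Phi_t$ preserves $J$, we obtain
\[
\cL_Y^2\omega=-d\bigl(d|\hat X|^2\circ J\bigr).
\]
Let $X$ run through a $\Kil$-orthonormal basis for $\fg$. The function $\sum|\hat X|^2$ is $G$-invariant, hence constant. Thus $\sum\cL_Y^2\omega=0$, and so also $\sum\cL_Y^2g=0$.

Let $k^0$ be the trace-free part of the restriction of $k$ to $S$. Expanding the $2\times2$ determinant gives
\[
\frac{d^2}{dt^2}\Big|_{t=0}\bM((\Phi_t)_\#V)=\frac12\int\bigl(\tr_S(\cL_Y^2g)-|k^0|^2\bigr)\,d\mu .
\]
These numbers are non-negative, and their sum over the basis is $-\frac12\sum\int|k^0|^2d\mu$. So each of them is zero, and $k^0=0$ almost everywhere. Since $k$ is $J$-invariant,
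\[
0=k(\xi,\xi)=2k(u,\bar v)=4\sqrt{-1}\,g(\nabla_u\hat X,\bar v).
\]
This is \eqref{eq:C2}.

Now fix $X$ in the basis, let $\Psi_s$ be the flow of any vector field $W$, and set
\[
m(t,s)=\bM((\Phi_t\circ\Psi_s)_\#V).
\]
The Hessian of $m$ at the origin is positive semi-definite, and $m_{tt}=0$ there. Hence $m_{ts}=0$ there. We have
\[
m_s(t,0)=\frac12\int\tr_{g^t|S}\bigl(\cL_Wg^t|S\bigr)\sqrt{\det\bigl(g^t(e_j,e_k)\bigr)}\,d\mu .
\]
Because $S$ has dimension two, the product of the trace and the square root depends only on the conformal class of $g^t|S$. Since $k^0=0$, this class differs from that of $g|S$ by $O(t^2)$, uniformly almost everywhere. Thus $m_s(t,0)=\delta_{g^t}(W)+O(t^2)$. Let $B=\cL_Y\nabla$ be the derivative of the Levi--Civita connection of $g^t$ at $t=0$. Lemma~\ref{lem:compare} gives
\[
0=m_{ts}(0,0)=-\int g\bigl(W,B(e_1,e_1)+B(e_2,e_2)\bigr)\,d\mu .
\]
As $W$ is arbitrary, $B(\xi,\bar\xi)=B(e_1,e_1)+B(e_2,e_2)$ vanishes almost everywhere.

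Finally, $B(w,w')=\nabla^2_{w,w'}Y+R(Y,w)w'$, and the Killing field $\hat X$ satisfies $\nabla^2_{w,w'}\hat X=R(w,\hat X)w'$. For $w'$ of type $(1,0)$ it follows that
\[
B(w,w')=JR(w,\hat X)w'-R(w,J\hat X)w'=2\sqrt{-1}\,R(w,\hat X^{0,1})w' .
\]
This vanishes if $w$ has type $(0,1)$. So the $(1,0)$-part of $B(\xi,\bar\xi)$ is $2\sqrt{-1}\,R(u,\hat X^{0,1})v$. The fields $\hat X$ span every tangent space, and \eqref{eq:C1} follows.
\end{proof}

\begin{definition}
\label{def:signed}
A plane $S$ is \emph{signed} if $I(u)\cap I(v)=\emptyset$. The nodes in $I(u)\cup I(v)$ are then said to be \emph{active} for $S$.
\end{definition}

If $S$ is signed and $i$ is not active, then $d\pi_i$ vanishes on $S$. If $i$ is active, then $S$ has a unique orientation for which
\[
d\pi_i(e_2)=J\,d\pi_i(e_1)\neq0
\]
for each positive basis. We call it the \emph{$i$th orientation}. Every signed plane has at least one active node.

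Suppose that almost all tangent planes of $V$ are signed. Let $A_i$ be the set of points of $A$ at which $i$ is active. We define a current $T_i$ by
\begin{equation}
\label{eq:Ti}
T_i(\eta)=\int_{A_i}\eta(e_1,e_2)\,d\mu ,
\end{equation}
where $\eta$ is a $2$-form and $e_1,e_2$ is positive for the $i$th orientation.

\begin{proposition}
\label{prop:cons}
Let $V$ be stable. Then almost all of its tangent planes are signed, and for each $i\in I$ we have
\begin{equation}
\label{eq:cons}
T_i\bigl(d(f\,\pi_i^*\eta)\bigr)=0
\end{equation}
for all smooth functions $f$ on $M$ and all smooth $1$-forms $\eta$ on $M_i$.
\end{proposition}

\begin{proof}
The first statement follows from Propositions~\ref{prop:stable} and \ref{prop:pairs}.

Let $h=\sum x_i'g_i$ with any $x_i'>0$. This is the K\"ahler metric of another orbit with the same $K$ and $J$, so \eqref{eq:LC} applies to it as well. The tensor $D=\nabla^h-\nabla$ vanishes on pairs of vectors of opposite types, since $\Lambda_yv$ does not depend on the $x_i$. Also $D(u,v)$ is a linear combination of the brackets $[u_r,v_s]$, which vanish almost everywhere by Proposition~\ref{prop:pairs}(3). Thus $D(\xi,\bar\xi)=0$ almost everywhere, and $\delta_h=0$ by Lemma~\ref{lem:compare}. Since $\delta_h$ is linear in $h$, we conclude that $\delta_{g_i}=0$ for each $i$.

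Let $\Psi_s$ be the flow of $W$, and set $w_j=d(\pi_i\circ\Psi_s)(e_j)$. We have
\[
\tfrac12\bigl(|w_1|^2+|w_2|^2\bigr)-\omega_i(w_1,w_2)=\tfrac12|Jw_1-w_2|^2 .
\]
On $A_i$, with the $i$th orientation, the right side is $O(s^2)$. Off $A_i$ we have $|w_j|^2=O(s^2)$. Differentiating at $s=0$ and integrating, we obtain
\[
0=\delta_{g_i}(W)=T_i(\cL_W\omega_i)=T_i\bigl(d(\omega_i(W,\cdot))\bigr).
\]
Because $\pi_i$ is a submersion and $\omega_i$ is non-degenerate on $M_i$, every form $f\,\pi_i^*\eta$ equals $\omega_i(W,\cdot)$ for some smooth $W$.
\end{proof}

\section{A reciprocity law}
\label{sec:rec}

Throughout this section $V$ is a stable integral $2$-varifold. Equation \eqref{eq:cons} is weaker than the statement that $T_i$ is a cycle, and the tangent planes of $T_i$ need not be complex for any one complex structure on $M$. We will show nevertheless that $V$ is semialgebraic, by comparing its intersections with the hyperplanes of $P_i$ and of $P_j$.

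We regard each projective space as a real algebraic set of Hermitian projections. Then $M\subset\prod P_i$ is a real algebraic set, and the $\pi_i$ are coordinate projections. The facts that we use about semialgebraic sets can be found in \cite{BCR}.

Let $Q_i$ be the projective space dual to $P_i$, with its unitarily invariant probability measure. For $\sigma\in Q_i$ and $p\in M$, let $|\sigma(p)|$ be the modulus of the pairing of unit vectors that represent $\sigma$ and $\pi_i(p)$. We will say that $\sigma$ \emph{passes through} $p$ if $|\sigma(p)|=0$.

Let $\rho$ be a smooth real function on $Q_i$ with integral zero, and set
\[
\phi_\rho(p)=\int\rho(\sigma)\log|\sigma(p)|^2\,d\sigma .
\]
This is the pull-back of a function on $P_i$, which is smooth because the unitary group acts transitively and derivatives can be moved onto $\rho$. We normalize $d^c$ as in the Poincar\'e--Lelong formula \cite{GH}. On $P_i$, the form $dd^c\phi_\rho$ is then the average, with weight $\rho$, of the currents of integration over the hyperplanes. A hyperplane that is transverse to the complex line $d\pi_i(S_p)$ meets it positively. So the area formula, applied to the projection of
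\begin{equation}
\label{eq:inc}
\{(p,\sigma)\in A_i\times Q_i:\ \sigma\text{ passes through }p\}
\end{equation}
to $Q_i$, gives
\begin{equation}
\label{eq:crofton}
T_i(f\,dd^c\phi_\rho)=\int\rho(\sigma)\sum_{p\in A_i(\sigma)}\theta(p)f(p)\,d\sigma
\end{equation}
for continuous $f$. Here $A_i(\sigma)$ is the set of points of $A_i$ through which $\sigma$ passes, and $\sum_{A_i(\sigma)}\theta$ is an integrable function of $\sigma$. For $f=1$ the left side is zero by \eqref{eq:cons}. Hence there is an integer $d_i\ge0$ such that
\[
\sum_{p\in A_i(\sigma)}\theta(p)=d_i\qquad\text{for almost every }\sigma\in Q_i .
\]

For $i,j\in I$, possibly equal, and for $\sigma\in Q_i$ and $\tau\in Q_j$, define
\[
U_{ij}(\sigma,\tau)=\sum_{p\in A_i(\sigma)}\theta(p)\log|\tau(p)|^2 .
\]
This function is integrable on $Q_i\times Q_j$, since $\int\log|\tau(p)|^2d\tau$ is a finite constant. The next proposition plays the role of Weil's reciprocity law for two meromorphic functions on a compact Riemann surface \cite{GH}. Because only absolute values appear in it, it survives changes of orientation.

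\begin{proposition}
\label{prop:rec}
There are integrable functions $a$ on $Q_i$ and $b$ on $Q_j$ such that, almost everywhere,
\[
U_{ij}(\sigma,\tau)-U_{ji}(\tau,\sigma)=a(\sigma)+b(\tau).
\]
\end{proposition}

\begin{proof}
Let $\rho$ and $\rho'$ be smooth functions with integral zero on $Q_i$ and $Q_j$, and set $\phi=\phi_\rho$ and $\phi'=\phi_{\rho'}$. By \eqref{eq:crofton} and then \eqref{eq:cons},
\[
\iint\rho(\sigma)\rho'(\tau)U_{ij}(\sigma,\tau)\,d\sigma\,d\tau=T_i(\phi'\,dd^c\phi)=-T_i(d\phi'\wedge d^c\phi).
\]
For $p\in A_i$, the map $d\pi_i$ carries the positive rotation of $S_p$ through a right angle to $J$. So the restriction of $d^c\phi$ to $S_p$ is a universal constant $c$ times the Hodge star of the restriction of $d\phi$. For $p\notin A_i$ the restriction of $d\phi$ is zero. The expression above is therefore
\[
-c\int_A\bigl\langle d\phi'|S,\ d\phi|S\bigr\rangle\,d\mu .
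\]
No orientation appears in this integral, and we arrive at the same integral if we start from $U_{ji}$. Thus $U_{ij}(\sigma,\tau)-U_{ji}(\tau,\sigma)$ is annihilated by all of the products $\rho(\sigma)\rho'(\tau)$, and so it has the stated form.
\end{proof}

\begin{lemma}
\label{lem:poly}
There is a real polynomial function $F_{ij}$ on $Q_i\times Q_j$ such that, for almost every $\sigma$ and for every $\tau$,
\begin{equation}
\label{eq:poly}
F_{ij}(\sigma,\tau)=e^{-a(\sigma)}\prod_{p\in A_i(\sigma)}|\tau(p)|^{2\theta(p)} .
\end{equation}
\end{lemma}

\begin{proof}
Denote the right side by $F(\sigma,\tau)$. For almost every $\sigma$, the function $F(\sigma,\cdot)$ belongs to the finite-dimensional space $\cH$ of polynomial functions of degree at most $d_i$ on $Q_j$. By Proposition~\ref{prop:rec} we have $F=\exp(U_{ji}+b)$ almost everywhere. So for almost every $\tau$ the function $F(\cdot,\tau)$ agrees almost everywhere with a polynomial $F^\tau$ on $Q_i$. Such $\tau$ are dense. Among them we can therefore choose $\tau_1,\dots,\tau_N$ whose evaluation functionals form a basis for the dual of $\cH$. Let $H_1,\dots,H_N\in\cH$ be the dual basis. Then $F_{ij}(\sigma,\tau)=\sum_kF^{\tau_k}(\sigma)H_k(\tau)$ is as required.
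\end{proof}

\begin{theorem}
\label{thm:semialg}
The support of a stable integral $2$-varifold in $M$ is contained in a compact semialgebraic set of dimension at most two.
\end{theorem}

\begin{proof}
Fix $i$. Call $\sigma\in Q_i$ \emph{good} if $A_i(\sigma)$ is finite and \eqref{eq:poly} holds for all $j$ and $\tau$. Almost every $\sigma$ is good. Let $Y_i$ be the set of $q\in M$ such that $F_{ij}(\sigma,\tau)=0$ for all $j\in I$ and all $\sigma\in Q_i$ and $\tau\in Q_j$ that pass through $q$. This set is semialgebraic.

We claim that almost every $p\in A_i$ is in $Y_i$. Almost every hyperplane through $\pi_i(p)$ is transverse to $d\pi_i(S_p)$. So the projection of the set \eqref{eq:inc} to $Q_i$ has non-zero Jacobian almost everywhere, and the inverse image of a null set is null. By Fubini's theorem, for almost every $p\in A_i$, almost every $\sigma$ through $p$ is good. For such $\sigma$, equation \eqref{eq:poly} gives $F_{ij}(\sigma,\tau)=0$ whenever $\tau$ passes through $p$. By continuity this holds for all $\sigma$ through $p$, and the claim follows.

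Next, a good $\sigma$ passes through only finitely many points of $Y_i$. For if it passes through $q\in Y_i$, then by \eqref{eq:poly} every $\tau\in Q_j$ through $q$ passes through a point of the finite set $A_i(\sigma)$. This forces $\pi_j(q)\in\pi_j(A_i(\sigma))$ for every $j$, and the maps $\pi_j$ determine $q$.

Partition $Y_i$ into finitely many semialgebraic submanifolds on each of which $\pi_i$ has constant rank. Suppose that the rank on one of them is at least two. Any real $2$-plane in a complex vector space is mapped onto $\bC$ by some complex-linear functional. Hence some hyperplane meets this submanifold transversally at some point, and so do all nearby hyperplanes, including good ones. The intersections with the good ones are finite, so the submanifold has dimension two.

The submanifolds on which the rank is at most one meet $A_i$ in a $\mu$-null set. Indeed, at almost every point of such an intersection the plane $S_p$ is tangent to the submanifold, while $d\pi_i$ is injective on $S_p$. Thus, up to a null set, $A_i$ lies in a semialgebraic set of dimension at most two. The sets $A_i$ cover almost all of $A$, and taking the closure of a semialgebraic set does not raise its dimension.
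\end{proof}

\section{The classification of stable varifolds}
\label{sec:class}

For $\ep\in\{1,-1\}^I$, let $\prod M_i^{\ep_i}$ be the product of the $M_i$ with the complex structure of the $i$th factor multiplied by $\ep_i$. It is a projective manifold.

\begin{definition}
A \emph{signed curve} is a subset of $M$ that is an irreducible compact complex curve in $\prod M_i^{\ep_i}$ for some $\ep$. A \emph{piece} of a signed curve is a connected, relatively open, semialgebraic subset of its smooth locus.
\end{definition}

The tangent planes of a signed curve are signed, so the currents $T_i$ of \eqref{eq:Ti} are defined for any sum of pieces. We can now state the main theorem.

\begin{theorem}
\label{thm:main}
Let $M$ be a coadjoint orbit of a compact semisimple Lie group, with the K\"ahler metric \eqref{eq:sum}, and let $V$ be an integral $2$-varifold in $M$. The following conditions are equivalent.
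\begin{enumerate}
\item $V$ is stable.
\item $V$ is a finite sum, with positive integer coefficients, of pieces of signed curves, and $\partial T_i=0$ for every $i\in I$.
\item $\bM(\Psi_\#V)\ge\bM(V)$ for every diffeomorphism $\Psi$ that is isotopic to the identity.
\end{enumerate}
\end{theorem}

\begin{proof}
Clearly (3) implies (1). Assume (2). For any $g$-orthonormal pair $e_1,e_2$ we have, by \eqref{eq:sum},
\[
\sum_ix_i|\omega_i(e_1,e_2)|\le\tfrac12\sum_ix_i\bigl(g_i(e_1,e_1)+g_i(e_2,e_2)\bigr)=1,
\]
with equality if the plane is signed. Since $T_i$ is a cycle and $\Psi^*\omega_i$ is cohomologous to $\omega_i$, it follows that
\[
\bM(\Psi_\#V)\ge\sum_ix_iT_i(\Psi^*\omega_i)=\sum_ix_iT_i(\omega_i)=\bM(V).
\]
This is (3).

Now assume (1), and let $Y$ be the set provided by Theorem~\ref{thm:semialg}. After removing from $Y$ a closed semialgebraic set $Y'$ of dimension at most one, we are left with finitely many connected analytic semialgebraic surfaces $\Omega_k$, each open in $Y$, on which every $\pi_i$ has constant rank. Apply stationarity to vector fields that are tangent to $\Omega_k$, and whose supports meet $Y$ in compact subsets of $\Omega_k$. We find that the multiplicity of $V$ has distributional gradient zero on $\Omega_k$. So it is a constant integer $\theta_k\ge0$, and $V=\sum\theta_k\Omega_k$.

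Let $\theta_k>0$. Being signed is a closed condition, so all tangent planes of $\Omega_k$ are signed. The set of active nodes is constant on $\Omega_k$, and any two of the corresponding orientations agree everywhere or disagree everywhere. Thus $\Omega_k$ is a complex submanifold of $\prod M_i^{\ep_i}$ for some $\ep$.

In affine coordinates, $\Omega_k$ is locally the graph of holomorphic functions $f(z)$ that are semialgebraic. Each such $f$ satisfies a non-trivial polynomial equation $E(z,\bar z,f(z))=0$. In this analytic identity $z$ and $\bar z$ can be treated as independent variables, so $f$ is algebraic over $\bC(z)$. Hence $\Omega_k$ lies in an irreducible algebraic curve in $\prod M_i^{\ep_i}$. The normalization of that curve is connected and $M$ is real algebraic, so the whole curve lies in $M$. It is therefore a signed curve. After enlarging $Y'$ by the finitely many singular points of these curves, the $\Omega_k$ with $\theta_k>0$ are pieces.

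It remains to compute $\partial T_i$. We have written $V=\sum_C\theta_C\,C$, where $C$ runs over finitely many distinct signed curves and $\theta_C$ is a non-negative integer-valued function on $C$. Distinct signed curves meet in dimension at most one, by analytic continuation. Let $\Gamma$ be the union of $Y'$ and these intersections, so that each $\theta_C$ is locally constant off $\Gamma$. After the removal of finitely many points, $\Gamma$ consists of analytic arcs $\gamma$ with the following two properties. Each $C$ either is disjoint from $\gamma$, or contains $\gamma$ in its smooth locus. For each $i$, if $t$ is a unit tangent field along $\gamma$, then $d\pi_i(t)$ vanishes everywhere or nowhere.

Fix $\gamma$ and $t$, and set $I_\gamma=\{i:d\pi_i(t)\ne0\}$. If $C\supset\gamma$, then $I_\gamma$ is the set of nodes that are active along $\gamma$, which is also the set of $i$ for which $\pi_i$ is non-constant on $C$. The arc has two sides in $C$. The inward unit conormal $n$ of a side satisfies
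\[
d\pi_i(n)=\ep_i\,J\,d\pi_i(t)\qquad(i\in I_\gamma)
\]
for a vector of signs $\ep\in\{1,-1\}^{I_\gamma}$. The opposite side has the vector $-\ep$. The vector $\ep$ determines both $C$ and the side, because two irreducible complex curves in the same complex manifold that share an arc are equal. Let $\theta_\gamma(\ep)$ be the multiplicity of $V$ on the side with vector $\ep$, or $0$ if there is no such side.

On that side, the basis $t,n$ is positive for the $i$th orientation exactly when $\ep_i=1$. Orient $\gamma$ by $t$. Stokes' theorem for semialgebraic chains \cite[4.2.28]{Fed} then gives
\[
\partial T_i=\sum_{\gamma:\ i\in I_\gamma}\Bigl(\sum_\ep\theta_\gamma(\ep)\,\ep_i\Bigr)[\gamma].
\]
For $i\in I_\gamma$, apply \eqref{eq:cons} with $f$ supported near a point of $\gamma$ and with $\eta(d\pi_i(t))\neq0$ at that point. We find that the coefficient of $[\gamma]$ is zero. That is,
\begin{equation}
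\label{eq:balance}
\sum_\ep\theta_\gamma(\ep)\,\ep=0\qquad\text{for every arc }\gamma .
\end{equation}
Hence $\partial T_i=0$ for every $i$.
\end{proof}

Notice that condition (2) does not involve the numbers $x_i$. Thus all of the metrics \eqref{eq:sum} have the same stable integral $2$-varifolds. The balancing condition \eqref{eq:balance} has a further consequence.

\begin{corollary}
\label{cor:cycle}
Every stable integral $2$-varifold in $M$ is the underlying varifold of an integral cycle. The number of sheets that meet along any arc, counted with multiplicity, is even. In particular, there are no stable triple junctions.
\end{corollary}

\begin{proof}
For each non-empty $I'\subseteq I$, collect the pieces whose set of active nodes is $I'$, and give them the $i$th orientation for one fixed $i\in I'$. Only pieces with $I'=I_\gamma$ adjoin an arc $\gamma$. So by \eqref{eq:balance} each of these collections is a cycle. The pieces are disjoint, so no cancellation occurs when the cycles are added. The second statement follows on reducing one coordinate of \eqref{eq:balance} modulo $2$.
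\end{proof}

We turn to the question of when the pieces must close up. Recall that $\iota(M)$ is the largest number of pairwise non-adjacent marked nodes.

\begin{corollary}
\label{cor:tri}
Let $M$ be as in Theorem~\ref{thm:main}.
\begin{enumerate}
\item If $\iota(M)=1$, then the stable integral $2$-varifolds are exactly the finite sums of compact holomorphic curves.
\item If $\iota(M)=2$, then they are exactly the finite sums of signed curves, and so they are branched minimal surfaces. Some of them are not holomorphic.
\item If $\iota(M)\ge3$, then there is a stable integral cycle that consists of four discs with a common boundary circle, and that is not a sum of branched minimal immersions of closed surfaces.
\end{enumerate}
\end{corollary}

\begin{proof}
A sum of signed curves satisfies condition (2) of Theorem~\ref{thm:main}, and so it is stable.

Conversely, let $V$ be stable and let $\iota(M)\le2$. We use the notation of the proof of Theorem~\ref{thm:main}. By Propositions~\ref{prop:stable} and \ref{prop:pairs}(2), adjacent active nodes define the same orientation on each piece. So if $\theta_\gamma(\ep)>0$, then $\ep$ is constant on each connected component of the subgraph $I_\gamma$ of the Dynkin diagram. There are at most two such components, since nodes in different components are non-adjacent. If there are two, we can regard $\ep$ as one of the vectors $\pm(1,1)$ and $\pm(1,-1)$. As $(1,1)$ and $(1,-1)$ are linearly independent, equation \eqref{eq:balance} gives $\theta_\gamma(\ep)=\theta_\gamma(-\ep)$ for every $\ep$. The same is evident if there is only one component.

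Thus $\theta_C$ has the same value on the two sides of every arc. The complement of a finite set in the normalization of $C$ is connected, so $\theta_C$ is constant, and $V$ is a sum of signed curves. If $\iota(M)=1$, then any two marked nodes are adjacent. All active nodes then define the same orientation, and these curves are holomorphic.

For the examples, let $i_1,\dots,i_r$ be pairwise non-adjacent marked nodes. The three-dimensional subgroups of $G$ that correspond to these simple roots commute with each other. The orbit of $o$ under their product is a complex submanifold $(S^2)^r$ of $M$. On it, $\pi_{i_s}$ is a holomorphic embedding of the $s$th factor, and all of the other $\pi_i$ are constant. Identify $S^2$ with $\bC\cup\{\infty\}$, and set
\[
f_1(z)=z,\qquad f_{-1}(z)=1/\bar z .
\]
These two maps agree on the unit circle. For $r=2$, the sphere $z\mapsto(f_1(z),f_{-1}(z))$ is a signed curve that is not holomorphic.

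For $r=3$, let $\ep$ run through the four vectors
\[
(1,1,1),\qquad(1,-1,-1),\qquad(-1,1,-1),\qquad(-1,-1,1),
\]
and set
\[
D_\ep=\bigl\{(f_{\ep_1}(z),f_{\ep_2}(z),f_{\ep_3}(z)):|z|<1\bigr\}.
\]
These are four disjoint pieces of signed curves, with the common boundary $\gamma=\{(z,z,z):|z|=1\}$. When $\gamma$ is oriented counterclockwise, the vector of signs of $D_\ep$ is $\ep$. The four vectors have sum zero, so $\partial T_i=0$ for every $i$. By Theorem~\ref{thm:main} the varifold $\sum D_\ep$ is stable, and it underlies the integral cycle $T_{i_1}$. No two of the four vectors are opposite. So at each point of $\gamma$ the tangent cone is a union of four half-planes, no two of which form a plane. For a branched immersion of a closed surface every tangent cone is a union of planes.
\end{proof}

We remark that the cycle $T_{i_1}$ in the last example is homologous to twice the first factor of $(S^2)^3$, while its mass is twice the sum of the areas of all three factors. So it minimizes mass in its isotopy class but not in its homology class.

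The first case of Corollary~\ref{cor:tri} contains all orbits with second Betti number one, and the full flag manifolds of $SU(3)$, $Sp(2)$ and $G_2$. The second contains $S^2\times S^2$ and the full flag manifolds of $SU(4)$, $SU(5)$ and $F_4$. The third contains the full flag manifolds of $\mathrm{Spin}(8)$ and of all simple groups of rank at least five.

\end{document}
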